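# One-dimensional Anderson localization without moment assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Anderson model on ℤ, and on every strip, is localized for every single-site distribution that is not a point mass. The spectrum is almost surely pure point, the eigenfunctions decay exponentially, and exponential dynamical localization holds in expectation. No regularity or moment is assumed, and the Lyapunov exponents may be infinite. The result extends to block Jacobi operators with random hopping. When the first logarithmic moment is finite, we also obtain decay at the rate of the slowest Lyapunov exponent. This proves a conjecture of Macera and Sodin in a stronger form.

## 1. Introduction

### 1.1 Previous results

The Anderson model on ℤ is
$$(Hu)(n)=u(n+1)+u(n-1)+V_nu(n),$$
where the $V_n$ are i.i.d. with a law $\mu$ that is not a point mass. The first proofs of one-dimensional localization [GMP, KS] required regular randomness. For general $\mu$, the best known results are the following.

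- Carmona, Klein and Martinelli [CKM] proved localization assuming
$$\int |v|^\eta\,d\mu(v)<\infty\quad\text{for some }\eta>0. \tag{1.1}$$
Klein, Lacroix and Speis [KLS] extended this to strips. The later proofs [SVW, B+, JZ, GK] do not weaken (1.1). Ge and Zhao [GZ] derived exponential dynamical localization in expectation on ℤ from exponential large deviation estimates.
- Macera and Sodin [MS] treated block Jacobi operators under the analogue of (1.1). They proved almost sure decay of eigenfunctions and correlators at the slowest Lyapunov rate. They conjectured [MS, §4] that a sufficiently high logarithmic moment would be enough.
- Hurtado [H] partially answered this conjecture. He proved spectral localization on ℤ when $\int(\log^+|v|)^p\,d\mu<\infty$ for some $p>11$.

Heavy tails obstruct the usual Wegner estimate. If $V_0=0$ and $|V_{\pm1}|\ge R$, then $\phi=\delta_0-\delta_1/V_1-\delta_{-1}/V_{-1}$ satisfies $\|H\phi\|\le 3/R$. So a box has an eigenvalue within $3/R$ of $0$ with probability at least $\mu(\{0\})\,\mu(|v|\ge R)^2$. This can tend to zero arbitrarily slowly.

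### 1.2 New results

Fix $W\ge1$. Let the *coefficients* $(L_n,V_n)_{n\in\mathbb Z}$ be i.i.d. pairs of real $W\times W$ matrices, with $L_n$ invertible and $V_n$ symmetric. On $\ell^2(\mathbb Z;\mathbb C^W)$ consider
$$(Hu)(n)=L_nu(n+1)+V_nu(n)+L_{n-1}^{\top}u(n-1).$$
This operator is almost surely essentially self-adjoint on finitely supported sequences (see §6). Its transfer matrices are
$$A_n(E)=\begin{pmatrix}L_n^{-1}(E-V_n)&-L_n^{-1}\\ L_n^\top&0\end{pmatrix}\in \mathrm{Sp}(2W,\mathbb R).$$
Our only hypothesis is algebraic.

**(Z)** For every $E\in\mathbb R$, the support of the law of $A_0(E)$ generates a Zariski dense subgroup of $\mathrm{Sp}(2W,\mathbb R)$.

Goldsheid [G] proved that (Z) holds if $L_n\equiv 1$, the matrices in the support $\mathcal V$ of $V_0$ have no common nontrivial invariant subspace, and $\mathcal V-\mathcal V$ contains a matrix of rank one. More generally, the algebraic assumptions (B) and (C) of [MS] imply (Z); see [MS, §3.2].

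Write $H_{(a,b]}$ for the restriction of $H$ to the sites $a+1,\dots,b$, and $F(s,t)$ for the $(s,t)$ block of an operator $F$. For a compact interval $I$, the eigenfunction correlator is
$$Q_I(s,t)=\sup_{(\alpha,\beta]\ni s,t}\ \sup_{|f|\le \mathbf 1_I}\big\|f(H_{(\alpha,\beta]})(s,t)\big\|\le 1 .$$

**Theorem 1.** *Assume (Z). For every compact interval $I$ there are $C,c>0$ such that, for all $s,t\in\mathbb Z$,*
$$\mathbb E\,Q_I(s,t)\le Ce^{-c|s-t|},\qquad \mathbb E\sup_{r\in\mathbb R}\big\|\big(e^{-irH}\mathbf 1_I(H)\big)(s,t)\big\|\le Ce^{-c|s-t|}.$$
*Almost surely, $H$ has pure point spectrum and all its eigenfunctions decay exponentially.*

**Corollary 2.** *Let $\Gamma$ be a finite connected graph, possibly a single vertex. Let $\mu$ be any probability measure on $\mathbb R$ that is not a point mass. Then the conclusions of Theorem 1 hold for the Anderson model on $\mathbb Z\times\Gamma$ with single-site law $\mu$.*

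Indeed, here $\mathcal V-\mathcal V$ contains a nonzero multiple of each coordinate projection. A common invariant subspace is therefore a coordinate subspace, and it is trivial because $\Gamma$ is connected. So Goldsheid's criterion applies.

Now suppose that
$$\mathbb E\big[\log^+\|V_0\|+\log^+\|L_0\|+\log^+\|L_0^{-1}\|\big]<\infty. \tag{1.2}$$
Put $T_m(E)=A_m(E)\cdots A_1(E)$, and let $s_W$ denote the $W$-th largest singular value. By the Furstenberg–Kesten theorem, $m^{-1}\log s_W(T_m(E))$ converges almost surely to a constant $\gamma_W(E)$, the slowest nonnegative Lyapunov exponent.

**Theorem 3.** *Assume (Z) and (1.2). For every compact interval $I$ and every $s$, almost surely*
$$\limsup_{|t|\to\infty}|t|^{-1}\log Q_I(s,t)\le-\inf_I\gamma_W .$$
*Almost surely, every eigenpair $(E,u)$ of $H$ satisfies $\limsup_{|t|\to\infty}|t|^{-1}\log|u(t)|\le-\gamma_W(E)$.*

Thus both main theorems of [MS] hold with only the first logarithmic moment.

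### 1.3 Method and credits

Condition (1.1) says exactly that the potential is almost surely tempered. Dalang and Humeau [DH] found the same threshold for Lévy white noise. They choose test functions after seeing the sample, placed at its atoms and with sample-dependent widths. The process is constant between atoms, and independence shows that another atom seldom falls into such a random window. Neither fact depends on the size of the jumps.

Our argument has loosely similar features on the energy axis. Cut an eigenfunction where its amplitude is smallest.

1. If one side carries appreciable mass, the energy lies in a random window. The centre is one of a few points determined by that side, and the width is set by the amplitude at the cut (Lemma 4).
2. Between consecutive atoms of the Dirichlet spectrum, the relevant boundary data are essentially piecewise constant (Lemma 5). This lets us treat all widths at once.
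3. By independence, the other side is exponentially unlikely to match the window (Proposition 7).

Several other ideas have precedents. Testing one box at energies supplied by another is standard in multiscale analysis [vDK]. The scale $|E-E'|\,\|u\|^2$ is familiar from subordinacy theory [JL]. Replacing moments by blocks that succeed with high probability whatever the past is in the spirit of Gouëzel [Go]. Section 7 uses the endpoint argument of [MS].

## 2. Preliminaries

A *solution on $(a,b]$ with energy $E\in\mathbb R$* is a sequence $U(a),\dots,U(b)\in\mathbb R^{2W}$ with $U(n)=A_n(E)U(n-1)$. For $a<n\le b$, let $u(n)$ be the upper half of $U(n-1)$. This is the equation $Hu=Eu$ in the variables $U(n)=(u(n+1),L_n^\top u(n))$, and we also call the solution $u$. We write $\|u\|^2_{(a,b]}=\sum_{a<n\le b}|u(n)|^2$.

The set of solutions on $(a,b]$ depends only on the coefficients in $(a,b]$. A nonzero solution has $U(n)\neq0$ for all $n$.

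Let $D_-=\mathbb R^W\times\{0\}$ and $D_+=\{0\}\times\mathbb R^W$. The real eigenvectors of $H_{(a,b]}$ are the nonzero solutions with $U(a)\in D_-$ and $U(b)\in D_+$. In particular, eigenvalues have multiplicity at most $W$. More generally, if solutions $u_i$ with energies $E_i$ satisfy $\sum\xi_iU_i(a)\in D_-$ and $\sum\xi_iU_i(b)\in D_+$, then
$$H_{(a,b]}\sum\xi_iu_i=\sum\xi_iE_iu_i. \tag{2.1}$$

Let $\omega((q,p),(\tilde q,\tilde p))=p\cdot\tilde q-q\cdot\tilde p$, so that $|\omega(v,w)|\le|v||w|$. A one-step computation gives Green's formula for solutions $u,\tilde u$ with energies $E,\tilde E$:
$$(\tilde E-E)\langle u,\tilde u\rangle_{(a,b]}=\omega(U(b),\tilde U(b))-\omega(U(a),\tilde U(a)). \tag{2.2}$$

A *Lagrangian* is a $W$-dimensional subspace on which $\omega$ vanishes; $D_\pm$ are examples. A closed set $S$ of unit vectors is *$\delta$-isotropic* if $|\omega(v,w)|\le\delta$ for all $v,w\in S$.

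**Piercing fact.** *Suppose a family of compact intervals, with right endpoints bounded below, has no $M+1$ pairwise disjoint members. Then some set of at most $M$ points meets every member.*

To see this, let $t$ be the infimum of the right endpoints. The members not containing $t$ lie strictly to its right, and any finite collection of them is disjoint from some further member. So they include no $M$ disjoint members, and we conclude by induction.

Each statement in §§3 and 5 has a mirror image, with left and right exchanged, which has the same proof. Events asserting the existence of a solution will be semialgebraic in finitely many coefficients, hence Borel. We bound their probabilities by Fubini's theorem, so auxiliary sets need not be chosen measurably.

## 3. Two deterministic lemmas

The bounds in this section do not depend on the values of the coefficients.

**Lemma 4 (test energies).** *Fix the coefficients in $(x,b]$, a compact interval $J$, and $h>0$. There is a set $\mathcal T\subset J$ of at most $2W(b-x)(1+4h^{-2})$ points with the following property. Let $u$ be a solution on $(x,b]$ with energy $E\in J$ and $\|u\|_{(x,b]}>0$, such that $|U(b)|\le|U(x)|$ or $U(b)\in D_+$. Then*
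$$\operatorname{dist}(E,\mathcal T)\,\|u\|_{(x,b]}^2\le h\,|U(x)|^2 .$$

*Proof.* Treat the two alternatives at $b$ separately. Normalize $\|u\|_{(x,b]}=1$, and attach to $u$ the interval $[E-hr,E+hr]$, where $r=|U(x)|^2>0$.

Suppose $u_1,\dots,u_M$ have disjoint intervals $I_1,\dots,I_M$. Under either alternative, (2.2) gives
$$|E_i-E_k|\,|\langle u_i,u_k\rangle|\le2\sqrt{r_ir_k}.$$
By convexity and disjointness,
$$\sum_{k\ne i}\frac{2hr_k}{(E_k-E_i)^2}\le\sum_{k\neq i}\int_{I_k}\frac{dt}{(t-E_i)^2}\le\frac{2}{hr_i}.$$
Hence $\sum_{k\ne i}\langle u_i,u_k\rangle^2\le4h^{-2}$. The Gram matrix $G$ of the $u_i$ has rank at most $W(b-x)$, so
$$M^2=(\operatorname{tr}G)^2\le W(b-x)\operatorname{tr}G^2\le W(b-x)\,M\,(1+4h^{-2}).$$
Apply the piercing fact, and replace each piercing point by the nearest point of $J$. ∎

**Lemma 5 (boundary data between eigenvalues).** *For every $\delta\in(0,1)$ there is $\varepsilon=\varepsilon(\delta,W)\in(0,\delta/4)$ with the following property. Fix $E'\in\mathbb R$ and the coefficients in $(a,y]$. Let $\mathcal U$ be a family of solutions on $(a,y]$, with varying energies $E$, such that:*

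1. *$|U(y)|=1$ and $|E-E'|\,\|u\|^2_{(a,y]}\le\varepsilon$ for every member;*
2. *$|\omega(U(a),\tilde U(a))|\le\varepsilon$ for any two members;*
3. *the number of eigenvalues $\lambda$ of $H_{(a,y]}$ with $|\lambda-E'|\le|E-E'|$ is the same for all members.*

*Then $\{U(y):u\in\mathcal U\}$ is covered by $8W+1$ sets that are $\delta$-isotropic.*

It is essential that the number $8W+1$ does not depend on $\delta$.

*Proof.* Shift the energy so that $E'=0$. Let $u,\tilde u\in\mathcal U$ with $|E|\le|\tilde E|$. Since $|E|\le|E\tilde E|^{1/2}$, conditions 1 and 2 and formula (2.2) give
$$|E\langle u,\tilde u\rangle|\le\varepsilon,\qquad \big|\tilde E\langle u,\tilde u\rangle-\omega(U(y),\tilde U(y))\big|\le2\varepsilon. \tag{3.1}$$
Call the pair *separated* if $|\omega(U(y),\tilde U(y))|>\delta$, and attach to it the interval $[|E|,|\tilde E|]$. This interval has positive length, since $|E|=|\tilde E|$ would give $|\omega(U(y),\tilde U(y))|\le3\varepsilon$.

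We claim that no $M=4W+1$ such intervals are pairwise disjoint. Granting this, at most $4W$ points pierce them all. These points and their complementary intervals partition $[0,\infty)$ into at most $8W+1$ pieces. Two members whose values of $|E|$ lie in the same piece are not separated. Taking closures proves the lemma.

Suppose the claim fails. Then there are separated pairs $(u_i,\tilde u_i)$ with
$$|E_1|<|\tilde E_1|<|E_2|<\dots<|E_M|<|\tilde E_M|.$$
Define the $M\times M$ matrix $B_{ik}=\tilde E_k\langle u_i,\tilde u_k\rangle$. By (3.1),
$$|B_{ik}|\le\varepsilon\ \ (k<i),\qquad |B_{ik}|\le2\ \ (k\ge i),\qquad |B_{ii}|\ge\delta/2 .$$
The upper triangular matrices satisfying the last two bounds form a compact set of invertible matrices. So there is $c_0=c_0(\delta,W)>0$ such that, for all small enough $\varepsilon$,
$$|B\zeta|\ge c_0|\zeta|\qquad(\zeta\in\mathbb R^M). \tag{3.2}$$

Let $X$ be the space of $\xi\in\mathbb R^M$ with $\sum\xi_iU_i(a)\in D_-$ and $\sum\xi_iU_i(y)\in D_+$. Define $\tilde X$ in the same way from the $\tilde u_k$. Both spaces have codimension at most $2W$. Since $M>4W$ and $B$ is invertible, there is a nonzero $\zeta\in\tilde X$ with $\xi:=B\zeta\in X$.

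Put $f=\sum\xi_iu_i$, $g=\sum\zeta_k\tilde u_k$ and $H_0=H_{(a,y]}$. By (2.1),
$$\langle f,H_0g\rangle=\xi\cdot B\zeta=|\xi|^2 .$$
Let $\Pi$ be the spectral projection of $H_0$ onto $\{|\lambda|\le|E_1|\}$. By condition 3, all other eigenvalues satisfy $|\lambda|>|\tilde E_M|$. Splitting $f=\Pi f+(1-\Pi)f$ gives
$$|\langle f,H_0g\rangle|\le|E_1|\,\|f\|\,\|g\|+|\tilde E_M|^{-1}\|H_0f\|\,\|H_0g\| .$$
By condition 1 and (2.1), both $|E_1|^{1/2}\|f\|$ and $|\tilde E_M|^{-1/2}\|H_0f\|$ are at most
$$\sum_i|\xi_i|\,|E_i|^{1/2}\|u_i\|\le\sqrt{M\varepsilon}\,|\xi| .$$
The same bounds hold for $g$, with $\zeta$ in place of $\xi$. Thus $|\xi|^2\le2M\varepsilon|\xi||\zeta|$. This contradicts (3.2) once $2M\varepsilon<c_0$. ∎

## 4. One block

We use two classical theorems. Neither involves a moment assumption. A matrix is *proximal* if it has a unique eigenvalue of maximal modulus and this eigenvalue is simple. A semigroup is *strongly irreducible* if it preserves no finite union of proper nonzero subspaces.

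- **Goldsheid–Margulis** ([GM]; see also [BQ, Ch. 6]). A strongly irreducible semigroup of invertible real matrices contains a proximal element if its Zariski closure does.
- **Guivarc'h–Raugi** ([GR]; see [BL, Part A, Theorem III.3.1]). Let $Y_i$ be i.i.d. invertible real matrices whose support generates a strongly irreducible semigroup containing a proximal element. Then there is a random unit vector $Z$ such that, almost surely, every limit point of $Y_1\cdots Y_m/\|Y_1\cdots Y_m\|$ has range $\mathbb RZ$. Moreover, $\mathbb P(\langle Z,w\rangle=0)=0$ for every $w\ne0$.

For an interval $J$, let $3J$ be the concentric interval of three times the length.

**Lemma 6.** *Assume (Z). Fix $E_0\in\mathbb R$ and $p\in(0,1)$, and let $R=2$. For every large enough $m$ there are $\delta\in(0,1)$ and an interval $J=[E_0-\eta,E_0+\eta]$, with $0<\eta\le1$, such that:*

*(a) for every $\delta$-isotropic set $S$ and each choice of sign,*
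$$\mathbb P\big(\exists E\in J,\ \exists v\in S:\ |T_m(E)^{\pm1}v|\le R\big)\le p;$$

*(b) the number $\nu$ of eigenvalues of $H_{(0,m]}$ in $3J$ satisfies $\mathbb E e^\nu\le2e^W$.*

*If (1.2) holds and $0<\gamma<\gamma_W(E_0)$, the same is true with $R=e^{\gamma m}$.*

*Proof.* For a Lagrangian $\Lambda$, let $w_\Lambda\in\bigwedge^W\mathbb R^{2W}$ be the wedge of an orthonormal basis. The span $\mathcal W$ of these vectors is an irreducible representation of $\mathrm{Sp}(2W,\mathbb R)$, namely the last fundamental representation. This group is Zariski connected, and $\operatorname{diag}(2,\dots,2,\frac12,\dots,\frac12)$ acts proximally on $\mathcal W$. The Zariski closure of a subsemigroup is a group. Hence, by (Z), both theorems apply to the action of $Y_i=A_i(E_0)^\top$ on $\mathcal W$.

Write $T_m(E_0)=ODO'$, where $O,O'$ are orthogonal and symplectic and
$$D=\operatorname{diag}(s_1,\dots,s_W,s_1^{-1},\dots,s_W^{-1}),\qquad s_1\ge\dots\ge s_W\ge1 .$$
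Let $\Sigma_m=O'^\top D_-$. On $\mathcal W$, the matrix $Y_1\cdots Y_m=T_m(E_0)^\top$ has top singular value $s_1\cdots s_W$, with left singular vector $w_{\Sigma_m}$. It also has the singular value $s_1\cdots s_{W-1}/s_W$. Therefore, almost surely,
$$s_W\to\infty,\qquad \min_\pm|w_{\Sigma_m}\pm Z|\to0 .$$

Consider the orthogonal projection from a Lagrangian $\Lambda$ to $\Sigma_m$. Its singular values are at most $1$, and their product is $|\langle w_{\Sigma_m},w_\Lambda\rangle|$. So
$$|T_m(E_0)v|\ge s_W\,|\langle w_{\Sigma_m},w_\Lambda\rangle|\,|v|\qquad(v\in\Lambda).$$
By compactness of the unit sphere of $\mathcal W$, there is $r>0$ with $\mathbb P(|\langle Z,w\rangle|\le2r)\le p/4$ for all unit $w\in\mathcal W$. For either choice of $R$, we have $\mathbb P(rs_W\ge R+2)\to1$. Consequently, for all large $m$ and all $\Lambda$,
$$\mathbb P\big(|T_m(E_0)v|\ge(R+2)|v|\ \text{ for all }v\in\Lambda\big)\ge1-p/2. \tag{4.1}$$
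The same argument applies to $T_m(E_0)^{-1}$, which has the law of $A_m(E_0)^{-1}\cdots A_1(E_0)^{-1}$ and the same singular values as $T_m(E_0)$.

Fix such an $m$. Choose $K$ and $J$ so that, with probability at least $1-p/2$,
$$\|T_m(E_0)^{\pm1}\|\le K,\qquad \sup_{E\in J}\|T_m(E)^{\pm1}-T_m(E_0)^{\pm1}\|\le\tfrac12 .$$
For small $\delta$, every $\delta$-isotropic set lies within $1/K$ of the unit sphere of some Lagrangian. Indeed, a Hausdorff limit of such sets as $\delta\to0$ spans an isotropic subspace, which is contained in a Lagrangian. Together with (4.1), this proves (a).

As $J$ shrinks, $\nu\le mW$ decreases to $\dim\ker(H_{(0,m]}-E_0)\le W$. So (b) follows by dominated convergence, after shrinking $J$. ∎

## 5. A Wegner estimate with random width

Fix $E_0$, and choose constants in the following order.

- Define $p$ by $(8W+1)p=e^{-6W-10}$.
- Take $m,\delta,J$ from Lemma 6, with $R=2$.
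- Take $\varepsilon$ from Lemma 5.

Below, $C$ denotes constants depending only on these choices.

For a nonzero solution on $(a,b]$, where $b-a\ge2$, put
$$\rho(u)=\min_{a<y<b}|U(y)|^2 .$$
Call $u$ *admissible* if its energy lies in $J$ and both of the following hold:

- $U(a)\in D_-$ or $|U(a)|^2\le\rho(u)$;
- $U(b)\in D_+$ or $|U(b)|^2\le\rho(u)$.

**Proposition 7.** *Let $a<x<b$ and $N=b-a$, and suppose $x-a\ge N/2$. Fix $E'\in J$ and arbitrary values of the coefficients in $(x,b]$. The probability that some admissible solution satisfies*
$$|E-E'|\,\|u\|^2_{(a,b]}\le\varepsilon\rho(u) \tag{5.1}$$
*is at most $CNe^{-N/(2m)}$.*

*Proof.* Let $n=\lfloor(x-a-1)/m\rfloor\ge N/(2m)-1$. We may assume $n\ge1$. Put $y_j=a+1+jm$ for $0\le j\le n$, so that $a<y_j\le x$. The blocks $(y_{j-1},y_j]$ are i.i.d. Let $T^{(j)}(E)$ be the transfer matrix across block $j$, and let $\nu_j$ be the number of eigenvalues of $H_{(y_{j-1},y_j]}$ in $3J$.

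By Lemma 6(b) and Markov's inequality, outside an event of probability at most $e^{-n}$ we have
$$\nu_1+\dots+\nu_n\le(W+2)n. \tag{5.2}$$

Every solution satisfies $|U(y_j)|\le|U(y_{j-1})|$ for at least $n/2$ indices $j$, or the reverse inequality for at least $n/2$ indices. We treat the first case. The second is its mirror image: use the intervals $(y_j,b]$, reveal the blocks from right to left, and take the minus sign in Lemma 6(a).

*Step 1: types.* Cover the unit sphere of $\mathbb R^{2W}$ by finitely many closed caps of diameter at most $\varepsilon$. A *type* is either $D_-$ or a set $\{tv:0\le t\le1,\ v\text{ in a given cap}\}$. Any two vectors of one type satisfy $|\omega|\le\varepsilon$. If $u$ is admissible, a single type contains $U(a)/|U(y_j)|$ for all $j$.

*Step 2: eigenvalue counts.* For $E\in J$, let $k_j(E)$ be the number of eigenvalues $\lambda$ of $H_{(a,y_j]}$ with $|\lambda-E'|\le|E-E'|$. These eigenvalues lie in $3J$. Decoupling the last block is a perturbation of rank $2W$, so
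$$|k_j(E)-k_{j-1}(E)|\le2W+\nu_j .$$
On the event (5.2), the sequence $(k_j(E))_j$ therefore belongs to the deterministic set
$$\mathcal K=\Big\{k\in\mathbb Z^{n+1}:\ 0\le k_0\le WN,\ \sum_{j=1}^n|k_j-k_{j-1}|\le(3W+2)n\Big\}.$$
Since $\sum_{i\in\mathbb Z}e^{-|i|}<e$,
$$|\mathcal K|\le(WN+1)\,e^{(3W+2)n}\Big(\sum_{i\in\mathbb Z}e^{-|i|}\Big)^n\le(WN+1)\,e^{(3W+3)n}.$$

*Step 3: one block.* Fix a type $\mathcal C$ and a sequence $k\in\mathcal K$. Let $\mathcal U_j$ be the family of all solutions on $(a,y_{j-1}]$ with energy $E\in J$ and
$$|U(y_{j-1})|=1,\quad U(a)\in\mathcal C,\quad |E-E'|\,\|u\|^2_{(a,y_{j-1}]}\le\varepsilon,\quad k_{j-1}(E)=k_{j-1}.$$
This family depends only on the coefficients in $(a,y_{j-1}]$. Let $F_j$ be the event that some member satisfies $|T^{(j)}(E)U(y_{j-1})|\le1$. It depends only on the coefficients in $(a,y_j]$.

By Lemmas 5 and 6(a), the conditional probability of $F_j$, given the coefficients in $(a,y_{j-1}]$, is at most $(8W+1)p$. So the probability that at least $n/2$ of the $F_j$ occur is at most
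$$2^n\big((8W+1)p\big)^{n/2}\le e^{-(3W+4)n}.$$

*Step 4: conclusion.* Suppose (5.2) holds, and an admissible $u$ in the first case satisfies (5.1). Take its type and its sequence $(k_j(E))_j$. For every $j$, the restriction of $u/|U(y_{j-1})|$ belongs to $\mathcal U_j$. Hence at least $n/2$ of the corresponding events $F_j$ occur. Summing over the types and over $\mathcal K$ gives total probability at most $CNe^{-n}$. ∎

Set $\sigma=1/(12m)$. For $a<x<b$, let $\mathcal B(a,x,b)$ be the event that some admissible solution on $(a,b]$ satisfies
$$|U(x)|^2=\rho(u),\qquad \min\big(\|u\|_{(a,x]},\|u\|_{(x,b]}\big)\ge e^{-\sigma(b-a)}\|u\|_{(a,b]}. \tag{5.3}$$

**Proposition 8.** $\mathbb P(\mathcal B(a,x,b))\le Ce^{-\sigma(b-a)}$.

*Proof.* Let $N=b-a$. By mirror symmetry, assume $x-a\ge N/2$. Condition on the coefficients in $(x,b]$. Apply Lemma 4 with $h=\varepsilon e^{-2\sigma N}$ to obtain a set $\mathcal T\subset J$ with $|\mathcal T|\le CNe^{4\sigma N}$.

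An admissible solution satisfying (5.3) meets the hypotheses of Lemma 4. So, for some $E'\in\mathcal T$,
$$|E-E'|\,\|u\|^2_{(a,b]}\le e^{2\sigma N}|E-E'|\,\|u\|^2_{(x,b]}\le\varepsilon\rho(u).$$
By Proposition 7 and a union bound over $\mathcal T$, this has conditional probability at most
$$CN^2e^{4\sigma N-6\sigma N}\le C'e^{-\sigma N}.\qquad∎$$

## 6. Proof of Theorem 1

**Finite volume.** Let $s<t$ and $d=t-s$. Let $\mathcal G$ be the event that no $\mathcal B(a,x,b)$ with $a<s\le x<t\le b$ occurs. By Proposition 8,
$$\mathbb P(\mathcal G^c)\le C\sum_{N>d}N^2e^{-\sigma N}\le C'e^{-\sigma d/2}.$$

Work on $\mathcal G$. Let $(\alpha,\beta]$ contain $s$ and $t$, and let $u$ be a real eigenvector of $H_{(\alpha,\beta]}$ with eigenvalue in $J$. Choose three cuts depending on $u$.

- Let $x$ minimize $|U(\cdot)|$ on $[s,t-1]$.
- Let $a$ be the largest integer in $[\alpha,s-1]$ with $|U(a)|\le|U(x)|$, or $a=\alpha$ if there is none.
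- Let $b$ be the smallest integer in $[t,\beta]$ with $|U(b)|\le|U(x)|$, or $b=\beta$ if there is none.

The restriction of $u$ to $(a,b]$ is admissible, and $\rho(u)=|U(x)|^2$. Since $\mathcal B(a,x,b)$ does not occur,
$$|u(s)||u(t)|\le\|u\|_{(a,x]}\|u\|_{(x,b]}\le e^{-\sigma(b-a)}\|u\|^2_{(a,b]}\le\sum_{n\in(\alpha,\beta]}e^{-\sigma\max(d,|n-s|)}|u(n)|^2 .$$
For a real orthonormal eigenbasis $(u_k)$ we have $\sum_k|u_k(n)|^2=W$. Hence, whenever $|f|\le\mathbf 1_J$,
$$\|f(H_{(\alpha,\beta]})(s,t)\|\le\sum_{k:\,E_k\in J}|u_k(s)||u_k(t)|\le W\sum_{n\in\mathbb Z}e^{-\sigma\max(d,|n-s|)}\le Ce^{-\sigma d/2}.$$
On $\mathcal G$ this holds for all boxes at once. Since $Q_J\le1$, we get $\mathbb E\,Q_J(s,t)\le Ce^{-\sigma d/2}$.

The energy $E_0$ was arbitrary. A compact interval $I$ is covered by finitely many such intervals $J$, and $Q_I\le\sum Q_J$. As $Q_I$ is symmetric in $s$ and $t$, the first bound of the theorem follows.

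**Infinite volume.** Suppose $u\in\ell^2$ and $Hu=\pm iu$. Green's formula, extended bilinearly and applied to $u$ and $\bar u$, gives
$$\|u\|^2_{(a,b]}\le\|L_a\||u(a)||u(a+1)|+\|L_b\||u(b)||u(b+1)| .$$
Almost surely, $\|L_n\|$ is bounded along sequences tending to $+\infty$ and to $-\infty$. So $u=0$, and the finitely supported sequences form a core for a self-adjoint operator $H$. It follows that $H_{(-N,N]}\oplus0\to H$ in the strong resolvent sense.

Let $I'$ be a compact interval containing $I$ in its interior. For continuous $f$ with $|f|\le\mathbf 1_{I'}$, this convergence gives $\|f(H)(s,t)\|\le Q_{I'}(s,t)$. Approximating Borel functions in $L^1$ of the spectral measures at $s$ and $t$, we obtain
$$\sup_{|f|\le\mathbf 1_I}\|f(H)(s,t)\|\le Q_{I'}(s,t). \tag{6.1}$$
This gives the second bound of the theorem.

By the first bound, $\sum_te^{c|t-s|/2}Q_{I'}(s,t)$ has finite mean, with $c=c(I')$. So, almost surely, $Q_{I'}(s,\cdot)$ decays exponentially for every $s$ and every $I'$ with integer endpoints. By (6.1), the orbit $\{e^{-irH}\mathbf 1_I(H)\phi:r\in\mathbb R\}$ is then precompact for every finitely supported $\phi$ and every compact $I$. By the RAGE theorem, the spectrum is pure point.

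Finally, (6.1) shows that the vectors $\mathbf 1_{\{E\}}(H)\phi$ decay exponentially. They form a dense subspace of the eigenspace at $E$. That eigenspace has dimension at most $2W$, so they exhaust it. ∎

## 7. Proof of Theorem 3

It suffices to prove the following.

**Claim.** *If $0<\gamma'<\gamma_W(E_0)$, there is a compact interval $J$, with $E_0$ in its interior, such that almost surely*
$$\limsup_{|t|\to\infty}|t|^{-1}\log Q_J(1,t+1)\le-\gamma' .$$

Indeed, by stationarity the same then holds with any site in place of $1$. A finite cover of $I$ gives the first assertion of Theorem 3. For the second, take each rational $\gamma'>0$, cover $\{\gamma_W>\gamma'\}$ by the interiors of countably many such $J$, and apply (6.1) to $\mathbf 1_{\{E\}}$ as above.

**Constants.** Choose $\gamma\in(\gamma',\gamma_W(E_0))$ and $0<\tau<\min(\gamma,\frac14)$ with $(\gamma-\tau)(1-4\tau)\ge\gamma'$. The variables
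$$X_i=\gamma+\max_{|E-E_0|\le1}\log\|A_i(E)\|$$
are positive, i.i.d. and integrable. Use $X_i\le K+X_i\mathbf 1_{X_i>K}$ with $K$ large, and the strong law of large numbers. This gives $\kappa\in(0,1)$ such that, almost surely, for all large $d$,
$$\sum_{i\in S}X_i\le\tau^2d\qquad\text{whenever }S\subset[-3d,3d]\cap\mathbb Z\text{ and }|S|\le\kappa d. \tag{7.1}$$
Choose $p$ with $4p^{\kappa/2}\le e^{-1}$. Take $m$ and $J$ from Lemma 6, with $R=e^{\gamma m}\ge2$. Put $d=|t|$, $n=\lfloor\tau d/m\rfloor$ and $\ell=nm$.

**Bad energies.** For $y\in\mathbb Z$, divide $(y-\ell,y+\ell]$ into $2n$ blocks of length $m$. Fix $E$ and cuts $y-\ell\le a\le y\le b\le y+\ell$. Let $\Lambda_-(z)$ be the Lagrangian of values $U(z)$ of solutions with $U(a)\in D_-$. Define $\Lambda_+(z)$ likewise, using $U(b)\in D_+$.

Call a block $(z,z+m]\subset(a,b]$, with transfer matrix $T$, *regular* if
$$|Tv|>R|v|\ \text{ on }\Lambda_-(z)\setminus\{0\},\qquad |T^{-1}w|>R|w|\ \text{ on }\Lambda_+(z+m)\setminus\{0\}.$$
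Let $\mathcal E_y$ be the set of $E\in J$ such that, for some $a$ and $b$, more than $\kappa n$ of the blocks in $(a,b]$ are irregular.

Reveal the blocks from left to right for the first condition, and from right to left for the second. For each fixed $E\in J$, Lemma 6(a) gives
$$\mathbb P(E\in\mathcal E_y)\le2(\ell+1)^2\,4^np^{\kappa n/2}\le Cd^2e^{-n}.$$

There are $O(d^3)$ conditions in all. Each says that a symmetric matrix polynomial in $E$, of degree $O(d)$, is positive definite. The set where it holds is open. If that set is nonempty, its boundary points are zeros of the determinant, which is then a nonzero polynomial. Hence $\mathcal E_y$ is a union of $O(d^4)$ compact intervals.

If two such unions meet, an endpoint of one lies in the other. For $|y-y'|\ge2\ell$ they depend on independent coefficients, so
$$\mathbb P(\mathcal E_y\cap\mathcal E_{y'}\ne\emptyset)\le Cd^6e^{-n}.$$
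By the Borel–Cantelli lemma, almost surely for all large $d$ and all $E\in J$,
$$\{y\in[-2d,2d]:E\in\mathcal E_y\}\ \text{ lies in an interval }Y_E\text{ of length }2\ell. \tag{7.2}$$

**Decay at a good cut.** Let $d$ be large. Let $(\alpha,\beta]$ contain $1$ and $t+1$, and let $u$ be a real eigenvector of $H_{(\alpha,\beta]}$ with eigenvalue $E\in J$. Suppose $y\in[\alpha,\beta]\cap[-2d,2d]$ and $E\notin\mathcal E_y$. Put $a=\max(\alpha,y-\ell)$ and $b=\min(\beta,y+\ell)$. We show that
$$|U(y)|\le q\max_{a\le z\le b}|U(z)|,\qquad q=2e^{-\gamma\ell+\tau^2d}<1. \tag{7.3}$$

For a regular block $(z,z+m]$, and $v\in\Lambda_-(z)$, $w\in\Lambda_+(z)$, we have
$$2|v|\le|Tv|\le\|T\||v+w|+\tfrac12|w|\le\big(\|T\|+\tfrac12\big)|v+w|+\tfrac12|v|.$$
Since $\|T\|\ge1$, this gives
$$|v|\le\|T\|\,|v+w|. \tag{7.4}$$
As $\beta-\alpha>2\ell$, the interval $(a,b]$ contains at least $n$ blocks, so one is regular. By (7.4), $\Lambda_-$ and $\Lambda_+$ are transversal. Hence $U=U_-+U_+$ for unique solutions with $U_\pm(z)\in\Lambda_\pm(z)$.

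If $b<y+\ell$, then $b=\beta$ and $U_-=0$. Otherwise, let $(z,z+m]$ be the last regular block in $(y,y+\ell]$. Let $S$ consist of its sites and those of the irregular blocks in $(y,y+\ell]$. Then $|S|\le\kappa\ell+m\le\kappa d$.

Each regular block expands $U_-$ by at least $e^{\gamma m}$. Any block contracts it by at most $\|T^{-1}\|=\|T\|$. Combining this with (7.4) at $z$, and then using (7.1), we get
$$|U_-(y)|\le\exp\Big(-\gamma\ell+\sum_{i\in S}X_i\Big)|U(z)|\le\tfrac q2|U(z)| .$$
The mirror argument bounds $U_+(y)$, and (7.3) follows.

**Iteration.** Start from $y_0\in\{0,t\}$. By (7.2), we can apply (7.3) successively
$$\big\lfloor\min(d,\operatorname{dist}(y_0,Y_E))/\ell\big\rfloor$$
times without leaving $[-2d,2d]$. The two counts add up to at least $d/\ell-4\ge1/\tau-4$. Therefore
$$|u(1)||u(t+1)|\le|U(0)||U(t)|\le q^{1/\tau-4}\sum_{z\in[\alpha,\beta]\cap[-2d,2d]}|U(z)|^2 .$$
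Summing over an orthonormal eigenbasis gives
$$Q_J(1,t+1)\le q^{1/\tau-4}\,W\sum_{|z|\le2d}\big(1+\|L_z\|^2\big).$$
By (1.2), the last sum is almost surely $e^{o(d)}$. Also $d^{-1}\log q\to-\tau(\gamma-\tau)$. So the decay rate is at least $(\gamma-\tau)(1-4\tau)\ge\gamma'$. This proves the Claim and Theorem 3. ∎
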